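\documentclass[letterpaper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage,algpseudocode,hyperref}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Chk}{\mathit{Check}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Unconditional time lower bounds for turnstile streaming algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Time lower bounds for the classical turnstile streaming problems have been known only for non-adaptive algorithms, and adaptive algorithms are known to circumvent them. We prove the first super-constant bounds that hold for \emph{all} algorithms. In the cell probe model, any algorithm for heavy hitters that uses the optimal $O(\log n)$ words of space needs time $\Omega(\log\log n)$ for its updates or its queries. If its updates take constant time, its queries take time $(\log n)^{\Omega(1)}$. The same holds for point query and $\ell_p$ norm estimation with polynomially small failure probability. Without the space constraint, all of these problems can be solved in constant time.

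The bound $\log\log n$ is tight when time is averaged over $\log n$ consecutive operations. We give a space-optimal cell probe algorithm that attains it for heavy hitters, point query and $\ell_2$ estimation, and whose queries take constant time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A turnstile stream \cite{Mut05} describes a vector $v\in\Z^n$ that starts at zero. Each update $(i,\Delta)$ adds an integer $\Delta\in\{-M,\ldots,M\}$ to $v_i$. A streaming algorithm has to answer queries about $v$ while storing far fewer than $n$ words. Typical queries ask for a norm of $v$ \cite{AMS99}, for an estimate of one coordinate, or for the heavy hitters, the few coordinates that carry a large share of the norm \cite{CCF04,CM05}. These problems arise in network monitoring, where the time available per packet is as scarce a resource as memory \cite{TZ12}.

Their space complexity is well understood. For constant accuracy and failure probability $1/\poly(n)$, each can be solved with $O(\log n)$ words \cite{CCF04,KNW10}, which matches known lower bounds \cite{JST11,JW13}. The standard algorithms, as well as later ones with fast decoding \cite{LNNT16}, spend time $\Theta(\log n)$ on an update. With $O(n)$ words, on the other hand, constant time is easy. Thus any time lower bound must come from the space constraint. This separates these problems from online multiplication and Hamming distance \cite{CJ11,CJS13}, whose time lower bounds hold for any amount of memory.

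Larsen, Nelson and Nguy\~{\^e}n \cite{LNN15} asked whether cell probe techniques can give time lower bounds for the classical turnstile problems. They singled out two cases: whether a small failure probability must cost time, and whether heavy hitters requires logarithmic time. They obtained bounds for \emph{non-adaptive} algorithms, in which the cells probed by an update do not depend on the memory contents. For polylogarithmic space and polynomially small failure probability, such algorithms need update time $\Omega(\sqrt{\log n/\log\log n})$.

Alman and Yu \cite{AY20} then showed that the restriction matters. By buffering updates and applying them with fast matrix multiplication, they achieved optimal space and cell probe update time $(\log n)^{\omega/2-1+o(1)}$, where $\omega$ is the matrix multiplication exponent. This is below the non-adaptive bound, although their queries still take time at least $\log n$. They also showed that a super-constant lower bound on the update time alone would imply a super-linear time lower bound for RAM computations in linear space, a notorious barrier. To our knowledge, nothing has ruled out that these problems can be solved in optimal space with constant time for every operation.

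\begin{question}\label{que:main}
Does small space force a turnstile streaming algorithm for a classical problem to be slow, with no restriction on how the algorithm works? If so, how slow?
\end{question}

\paragraph{Our Results.}
We answer Question~\ref{que:main} in the cell probe model \cite{Yao81}. The memory consists of $S$ cells of $w=\Theta(\log n)$ bits, and an algorithm keeps no other state between operations. It is charged one unit for each cell it probes (reads or writes), and may choose its probes adaptively. Computation is free. In the lower bounds we also give the algorithm free access to its position in the stream and to an unlimited random string.

The update time $t_u\ge 1$ and the query time $t_q$ bound the expected number of probes of a single operation, over all streams and all positions. Our lower bounds therefore apply to worst case time as well. The failure probability $\delta$ bounds the error probability of each query on each fixed stream. We assume that $n^3\le M\le\poly(n)$ and that streams have length $\poly(n)$.

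Fix a constant $\gamma>0$. Let $1\le p\le 2$ and $0<\eps\le 1/4$, put $k=\lfloor(4\eps)^{-p}\rfloor$, and assume $k\le n^{1-\gamma}$. We consider the following queries.
\begin{itemize}
\item \textbf{$\ell_p$ heavy hitters} ($\delta\le 1/2$): return a list of at most $(2/\eps)^p$ indices that contains every $i$ with $|v_i|>\eps\|v\|_p$.
\item \textbf{Point query} ($\delta\le n^{-\gamma}$): given $i$, return $v_i\pm\eps\|v\|_p$.
\item \textbf{$\ell_p$ estimation} ($\delta\le n^{-\gamma}$): return a number between $\|v\|_p/2$ and $2\|v\|_p$. For this problem we set $k=1$.
\end{itemize}
Each can be solved with $O(k\log n)$ words \cite{CCF04,JST11,KNW10}. Write $G=\max\{1,S/(k\log n)\}$ for the space overhead of an algorithm. Let $\tau=t_q/k$ for heavy hitters, whose output has size $\Theta(k)$, and let $\tau=t_q$ for the other two problems. Our bounds are as follows.
\begin{itemize}
\item Every algorithm for any of the three problems satisfies
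\[
t_u\cdot\log\left(2+\frac{\tau}{t_u}\right)=\Omega\left(\frac{\log\log n}{G}\right)
\]
(Corollary~\ref{cor:lower}). In particular, space $O(k\log n)$ forces $t_u+\tau=\Omega(\log\log n)$. If in addition $t_u=O(1)$, then $\tau=(\log n)^{\Omega(1)}$.

\item For constant $\eps$, heavy hitters, point query and $\ell_2$ estimation can be solved with $O(\log n)$ words, failure probability $1/\poly(n)$ and $t_q=O(1)$, so that any $m\ge\log n$ consecutive updates take $O(m\log\log n)$ probes (Theorem~\ref{thm:upper}).
\end{itemize}

The lower bound is already witnessed by $\Theta(k\log n)$ consecutive operations. Hence for constant $\eps$ the two results meet: in optimal space, the time per operation, averaged over $\log n$ consecutive operations, is $\Theta(\log\log n)$ (Corollary~\ref{cor:tight}). In this measure both cases raised in \cite{LNN15} are settled. For $\ell_2$ estimation in optimal space, lowering $\delta$ from a constant to $1/\poly(n)$ does cost time, but the factor is $\log\log n$ rather than $\log(1/\delta)$. Heavy hitters needs super-constant time, but exponentially less than $\log n$.

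\begin{remark}
\textup{The lower bound is caused entirely by the space constraint. With $O(n)$ words one can store $v$ and $\sum_i\lceil|v_i|^p\rceil$, keep the nonzero coordinates in linked lists according to $\lfloor\log|v_i|\rfloor$, and mark the non-empty lists in $O(1)$ words. This gives $t_u=O(1)$ and $\tau=O(1)$ for all three problems.}
\end{remark}

\begin{remark}
\textup{We do not bound the update time of algorithms with arbitrarily slow queries, and this is how we avoid the barrier of \cite{AY20}. In the averaged measure no such bound exists, since $S$ buffered updates can be applied to a linear sketch of $S$ words with $O(S)$ probes. There are further limitations. The lower bound is trivial once $G\ge\log\log n$. Its hard stream has negative coordinates, and it begins with $3n$ preparatory updates, so it gives no bound on the average over a whole stream. The upper bound uses free computation and is not a worst case bound for single updates.}
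\end{remark}

\paragraph{Technique.}
As in \cite{LNN15} and in earlier space lower bounds \cite{DIPW10,JST11}, the hard vector has coordinates of geometrically decreasing magnitudes, and they are removed from the largest to the smallest. At each of $\Theta(\log n)$ scales we place one \emph{target} and several \emph{decoys}. After the decoys of a scale are deleted, the target is the heavy hitter and the algorithm must name it. There are too many decoys for the algorithm to remember.

In a linear sketch, the low-order digits of a decoy disturb the counters at all smaller scales. The deletion of a decoy is therefore relevant to every later query. This is the setting of the \emph{information transfer} technique of P{\v a}tra{\c s}cu and Demaine \cite{PD06}, which on $\Theta(\log n)$ operations gives $\Omega(\log\log n)$ probes per operation. The difficulty is to prove that an \emph{arbitrary} algorithm suffers from the same disturbance. The usual two-player reduction cannot show this, because a player who knows the vector can sketch each scale separately. Nor can we simply replace the algorithm by a linear sketch \cite{LNW14,JLY26}, since those reductions do not preserve the probes.

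We insert the vector as three random additive shares. Additive sharing has been used to relate streaming to linear sketching \cite{KMSY18,HLY19}. Here it shows that the algorithm sees the vector only through two independent additive noise terms, each of nearly full entropy. The main new step is to write a target as the \emph{sum of two decoys} of any larger scale, which share an index and cancel in all digits but one. We pass one of the two through each noise term. There it is just one more decoy among many, and the algorithm learns little about it. The result is a general hiding theorem, proved in Section~\ref{sec:hiding}: until the algorithm is told the decoys of a large scale, it knows little about the targets at smaller scales. Section~\ref{sec:implications} derives the time lower bounds, and Section~\ref{sec:upper} gives the matching algorithm.

\section{Target Hiding}
\label{sec:hiding}

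This section bounds what a small-space algorithm can remember about a certain random vector. Queries and running time play no role yet. Throughout, logarithms are in base two, $n$ is sufficiently large, and $H$ and $I$ denote entropy and mutual information.

Let $\beta=32$, and let $k\le n$, $K$, $D$ and $s$ be positive integers with
\begin{equation}\label{eq:params}
\beta^s\ge 4K\qquad\text{and}\qquad\beta^{D+s}\le n^{1/4}.
\end{equation}
Fix $k$ disjoint \emph{blocks} of $n_0=\lfloor n/k\rfloor$ indices each. An \emph{item} is a vector $xe_i$, where $e_i$ is the $i$th unit vector. For a \emph{stage} $j\in\{1,\ldots,D\}$ and a block $b$ we define two kinds of random item. In both, the index $i$ is uniform in block $b$ and independent of $x$.
\begin{itemize}
\item A \emph{decoy} has $x=\sum_{d=1}^{j}\xi_d\beta^d$, where the $\xi_d$ are independent uniform signs.
\item A \emph{target} has $x=\xi u_j$, where $\xi$ is a uniform sign and $u_j=2\beta^{j+s}$.
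\end{itemize}
For every stage and block we draw one target, $K$ decoys of \emph{color} $1$ and $K$ decoys of color $2$. All items are independent, and their indices may collide. Let $z$ be the sum of all items. In any one block, the items of the stages below $j$ have total magnitude at most
\begin{equation}\label{eq:noise}
u_j/31+4K\beta^{j-1}\le u_j/10 .
\end{equation}
Taking $j=D+1$ shows that every sum of drawn items has entries of magnitude at most $\sqrt n$.

Next draw $R_1$ and $R_2$ independently and uniformly from $\{0,\ldots,n^2-1\}^n$, and let $R_3=z-R_1-R_2$. The stream begins by adding $R_1$, $R_2$ and $R_3$ to $v$, in this order and one coordinate at a time. After these $3n$ updates, $v=z$. Fix an algorithm with $S$ cells, and let
\[
T=(\text{its random string},\ \text{its memory after }R_1,\ \text{its memory after }R_2).
\]
Its memory after $R_3$ is a function of $(T,R_3)$.

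We use the following standard inequalities \cite{KV83}.

\begin{lemma}\label{lem:sum}
If $X,Y,Z$ are independent, finitely supported random vectors, then $H(X)\le H(X+Y)$ and
\[
H(X+Y+Z)-H(X+Y)\le H(X+Z)-H(X).
\]
\end{lemma}
\begin{proof}
First, $H(X+Y)\ge H(X+Y\mid Y)=H(X)$. The two sides of the second inequality are $I(Z;X+Y+Z)$ and $I(Z;X+Z)$, so it follows by data processing.
\end{proof}

\begin{theorem}\label{thm:hiding}
For every algorithm with $S$ cells there is a non-decreasing function $\Phi$ on $\{0,\ldots,D\}$, with $\Phi(D)-\Phi(0)\le 5Sw$, that has the following property.

Let $B$ divide $K$, and let $0\le j_0<j_1\le D$. Let $U,L\subseteq\{j_0+1,\ldots,j_1\}$ be sets of stages such that $|L|=B|U|$, and $j\ge\ell+s$ for all $j\in U$ and $\ell\in L$. Let $\Theta$ be the list of targets of the stages in $L$. Let $V$ be the list of all items except $\Theta$, the decoys of the stages in $U$, and the decoys of the stages $1,\ldots,j_0$. Then
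\[
I(\Theta;\,T,R_3,V)\le\frac BK\bigl(\Phi(j_1)-\Phi(j_0)\bigr).
\]
\end{theorem}

We first explain the statement. One should think of $\Phi(j_1)-\Phi(j_0)$ as the part of the memory that the algorithm devotes to the stages between $j_0$ and $j_1$. An observer who knew all other items could use this part to recover the targets in $L$. The theorem says that withholding the decoys of the earlier stages $U$ makes all but a $B/K$ fraction of it useless. Two facts drive the proof. By Lemma~\ref{lem:sum}, each further decoy added to a noisy sum reveals less than the one before. Moreover, the two decoys that make up a target may be dependent, because they pass through independent noise.

\begin{proof}[Proof of Theorem~\ref{thm:hiding}]
Fixing $T$ restricts $R_1$ to those vectors that lead to the first memory state. It restricts $R_2$ to those that lead from the first state to the second. Hence $R_1$ and $R_2$ are independent given $T$. The items are independent of $(T,R_1,R_2)$.

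For a color $\sigma\in\{1,2\}$ and a set of stages $J$, let $W^\sigma_J$ be the sum of the decoys of color $\sigma$ in the stages $J$, over all blocks. Write $W^\sigma_{\le j}$ when $J=\{1,\ldots,j\}$. Define
\[
\Phi_\sigma(j)=H(W^\sigma_{\le j}-R_\sigma\mid T),\qquad \Phi=\Phi_1+\Phi_2 .
\]
By Lemma~\ref{lem:sum}, $\Phi_\sigma$ is non-decreasing. The two memory states have $2Sw$ bits, so $\Phi_\sigma(0)\ge n\log(n^2)-2Sw$. Each entry of $W^\sigma_{\le D}-R_\sigma$ takes at most $n^2+2\sqrt n$ values, so $\Phi_\sigma(D)\le n\log(n^2)+1$. Thus $\Phi(D)-\Phi(0)\le 4Sw+2\le 5Sw$.

Let $A$ be the sum of the targets in $\Theta$, and put
\[
Z_\sigma=W^\sigma_U+W^\sigma_{\le j_0}-R_\sigma .
\]
Subtracting the items of $V$ from $R_3$ leaves $A+Z_1+Z_2$. The list $V$ is independent of $(\Theta,T,Z_1,Z_2)$, and $\Theta$ is independent of $T$. Therefore
\begin{equation}\label{eq:reduce}
I(\Theta;\,T,R_3,V)=I(\Theta;\,A+Z_1+Z_2\mid T).
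\end{equation}

We now split the targets. Fix a $B$-to-one map $\ell\mapsto j(\ell)$ from $L$ onto $U$. Consider a target $\xi u_\ell e_i$ with $\ell\in L$, and let $j=j(\ell)$, so that $\ell+s\le j$. Draw fresh uniform signs $\xi_d$ for $d\in\{1,\ldots,j\}\setminus\{\ell+s\}$, and set
\[
x^1=\xi\beta^{\ell+s}+\sum_{d\ne\ell+s}\xi_d\beta^d,
\qquad
x^2=\xi\beta^{\ell+s}-\sum_{d\ne\ell+s}\xi_d\beta^d .
\]
Then $x^1e_i+x^2e_i$ equals the target. Each of $x^1e_i$ and $x^2e_i$ is distributed exactly as a decoy of stage $j$ in the same block. Do this independently for all targets in $\Theta$, and let $A^\sigma$ be the sum of the items $x^\sigma e_i$. Then $A=A^1+A^2$. Each $A^\sigma$ is distributed as a sum $Q$ of independent decoys, $B$ for every stage of $U$ and every block.

Let $\Theta^*=(\Theta,A^1,A^2)$. Given $T$, the three variables $\Theta^*$, $Z_1$ and $Z_2$ are independent. By data processing and subadditivity of entropy,
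\begin{align}
I(\Theta;\,A+Z_1+Z_2\mid T)
&\le I(\Theta^*;\,A^1+Z_1,\,A^2+Z_2\mid T)\notag\\
&=H(A^1+Z_1,\,A^2+Z_2\mid T)-H(Z_1\mid T)-H(Z_2\mid T)\notag\\
&\le\sum_{\sigma=1}^{2}\bigl(H(A^\sigma+Z_\sigma\mid T)-H(Z_\sigma\mid T)\bigr).\label{eq:split}
\end{align}

It remains to bound each term. Let $Q_1,Q_2,\ldots$ be independent copies of $Q$, and define
\[
\varphi(r)=H(Q_1+\cdots+Q_r+W^\sigma_{\le j_0}-R_\sigma\mid T).
\]
With $r=K/B$, the vector $W^\sigma_U$ is distributed as $Q_1+\cdots+Q_r$. So the term for $\sigma$ in \eqref{eq:split} equals $\varphi(r+1)-\varphi(r)$. By Lemma~\ref{lem:sum}, applied for each value of $T$, the increments of $\varphi$ are non-increasing. Also $\varphi(0)=\Phi_\sigma(j_0)$. Finally $\varphi(r)\le\Phi_\sigma(j_1)$, because the remaining decoys of color $\sigma$ in stages up to $j_1$ are independent summands. Hence
\[
\varphi(r+1)-\varphi(r)\le\frac{\varphi(r)-\varphi(0)}{r}\le\frac BK\bigl(\Phi_\sigma(j_1)-\Phi_\sigma(j_0)\bigr).
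\]
Summing over $\sigma$ and using \eqref{eq:reduce} and \eqref{eq:split} proves the theorem.
\end{proof}

\section{Implications}
\label{sec:implications}

We now turn Theorem~\ref{thm:hiding} into time lower bounds. Write the target of stage $j$ in block $b$ as $\xi_{j,b}u_je_{i_{j,b}}$. Figure~\ref{fig:stream} shows the whole hard stream. As in \cite{LNN15}, it is phrased in terms of a procedure $\Chk$, and each streaming problem supplies its own version of this procedure.

\begin{figure}[ht]
\begin{algorithmic}[1]
\State Draw the items and the vectors $R_1,R_2,R_3$ as in Section~\ref{sec:hiding}.
\State Add $R_1$, $R_2$ and $R_3$ to $v$, one coordinate at a time.
\For{$j$ from $D$ down to $1$} \Comment{stage $j$}
  \State Subtract the $2Kk$ decoys of stage $j$ from $v$, with one update each.
  \For{$b$ from $1$ to $k$}
    \State Run $\Chk(i_{j,b},j,b)$. \Comment{this removes the target}
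  \EndFor
\EndFor
\end{algorithmic}
\caption{\label{fig:stream}The hard stream.}
\end{figure}

A call $\Chk(t,j,b)$ consists of the update $(t,-\xi_{j,b}u_j)$ and at most one query. The query and the order of the two operations are determined by $t$, $j$ and $b$. The call accepts or rejects on the basis of its arguments and the answers given so far in stage $j$. Let $C_{j,b}$ be the set of all $t$ in block $b$ for which $\Chk(t,j,b)$ would accept if it were run in place of $\Chk(i_{j,b},j,b)$, from the same memory state and with the same random string. The target is \emph{exposed} if
\[
i_{j,b}\in C_{j,b}\qquad\text{and}\qquad|C_{j,b}|\le\lambda:=n_0\,n^{-\gamma/2}.
\]
Since $k\le n^{1-\gamma}$, we have $\lambda\ge n^{\gamma/2}/2$. We say that an algorithm \emph{implements $\Chk$ with cost $\tau$} if, for all $K,D,s$ satisfying \eqref{eq:params}, the following hold in every stage:
\begin{itemize}
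\item the queries take at most $k\tau$ probes in expectation;
\item the expected number of exposed targets is at least $k/3$.
\end{itemize}

\begin{theorem}\label{thm:generic}
Let $G=\max\{1,S/(k\log n)\}$. Any algorithm that implements $\Chk$ with cost $\tau$ satisfies
\[
t_u\cdot\log\left(2+\frac{\tau}{t_u}\right)=\Omega\left(\frac{\log\log n}{G}\right).
\]
If $G=O(1)$, then the parameters can be chosen so that the stages consist of $\Theta(k\log n)$ operations in total and take $\Omega(k\log n\log\log n)$ probes in expectation. The implied constants depend only on $\gamma$, on $w/\log n$ and, in the second statement, on $G$.
\end{theorem}

\begin{proof}
By adding unused cells we may assume that $S=Gk\log n$. We may also assume $G\le\log\log n$, since $t_u\ge1$. Let $B$ be any integer with $1\le B\le\sqrt{\log n}$. For a sufficiently large integer constant $c_0$, set
\[
K=c_0B\lceil G\rceil,\qquad s=\lceil\log_\beta(4K)\rceil=O(\log\log n).
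\]
Let $h$ be the largest integer with $s(3B)^h\le(\log n)/25$, and let $D$ be the largest multiple of $s(3B)^h$ that is at most $(\log n)/25$. Then \eqref{eq:params} holds, $D\ge(\log n)/50$, and
\[
1\le h\le\log\log n,\qquad h=\Omega\bigl(\log\log n/\log(3B)\bigr).
\]
Let $P$ be the number of probes made during the $D$ stages. We will show that
\begin{equation}\label{eq:goal}
\E P=\Omega(hBDk).
\end{equation}
We may assume $\E P\le BDk\log\log n$, as otherwise \eqref{eq:goal} already holds.

\medskip\noindent\emph{The tree.}
We use information transfer on a tree of high degree \cite{PD06}, with a gap between the two intervals that are compared (see also \cite{CJS15}). For $g=0,\ldots,h$, partition the stages into intervals of length $s(3B)^g$, and call these the nodes of level $g$. A node of level $g\ge1$ has $3B$ children. Call the $B$ children that are executed first its \emph{sources}.

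For a source $U$, let $\cP_U$ be the set of cells probed during $U$. Let $\cR_U\subseteq\cP_U$ contain those that are probed again after $U$, but still within the parent of $U$. Charge each cell of $\cR_U$ to the first such probe. This probe determines the preceding probe to the same cell. Together the two determine $U$, since the parent of $U$ is the lowest node containing both, and $U$ is its child containing the earlier one. So no probe is charged twice, and
\begin{equation}\label{eq:charge}
\sum_U|\cR_U|\le P,
\end{equation}
where the sum is over the sources of all levels.

Fix a source $U$ with parent $\{j_0+1,\ldots,j_1\}$, and let $L$ be the union of the $B$ children of this parent that are executed last. Then $|L|=B|U|$. At least $B|U|\ge s$ stages lie between $U$ and $L$, so Theorem~\ref{thm:hiding} applies. Let $\Theta$ and $V$ be as in that theorem. The list $\Theta$ has $N=B|U|k$ targets, and $H(\Theta)=N(\log n_0+1)$. We describe a message from which a decoder who knows $(T,R_3,V)$ recovers $\Theta$.

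\medskip\noindent\emph{Encoding and decoding.}
The first part of the message consists of the sets $\cP_U$ and $\cR_U$, and the contents of the cells in $\cR_U$ at the end of $U$. The second part has one record for each target in $\Theta$, in stream order. A record begins with the sign of the target and a bit saying whether the target is exposed. Its remainder is specified below.

The decoder knows all items of the stages executed before $U$, so it can compute the memory at the start of $U$. It skips $U$, writes the supplied contents into the cells of $\cR_U$, and declares the cells of $\cP_U\setminus\cR_U$ \emph{forbidden}. All other cells now agree with the true memory at the end of $U$. The true execution probes no forbidden cell in the rest of the parent. So the decoder can follow this execution as long as it knows the operations. From $V$ it knows all of them except the calls to $\Chk$ in the stages of $L$.

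On reaching such a call, for stage $j$ and block $b$, the decoder reads the sign $\xi_{j,b}$ from the next record. For every $t$ in block $b$, it tries $\Chk(t,j,b)$ on a copy of its memory. It abandons the trial if a forbidden cell is probed. Let $C'$ be the set of $t$ whose trial finishes and accepts. A trial that finishes is a faithful execution of the algorithm, so $C'\subseteq C_{j,b}$. The trial for $t=i_{j,b}$ is part of the true execution and is never abandoned. Thus if the target is exposed, then $i_{j,b}\in C'$ and $|C'|\le\lambda$. In that case the record gives the rank of $i_{j,b}$ in $C'$, using $\lceil\log\lambda\rceil$ bits. Otherwise it gives the position of $i_{j,b}$ in its block, using $\lceil\log n_0\rceil$ bits. Either way the decoder learns the target, performs the true call, and continues. In the end it knows $\Theta$.

\medskip\noindent\emph{The size of the message.}
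The second part is a prefix-free code. At least $N/3$ targets are exposed in expectation, and each of them saves $(\gamma/2)\log n$ bits. So the entropy of the second part is at most
\[
N\Bigl(\log n_0+3-\frac\gamma6\log n\Bigr).
\]
For the first part, compare $\cP_U$ with the random set that contains each cell independently with probability $\theta=k/(2S)\le1/2$. Gibbs' inequality gives
\[
H(\cP_U)\le\E|\cP_U|\log\frac1\theta+S\log\frac1{1-\theta}\le\E|\cP_U|\log\frac{2S}{k}+k .
\]
Given $\cP_U$, the set $\cR_U$ and its contents take $|\cP_U|+w|\cR_U|$ further bits. Note that $\log(2S/k)=O(\log\log n)$. The entropy of the message is at least $H(\Theta\mid T,R_3,V)$, so Theorem~\ref{thm:hiding} yields
\begin{equation}\label{eq:node}
w\E|\cR_U|+O(\log\log n)\E|\cP_U|+k
\ \ge\ N\Bigl(\frac\gamma6\log n-2\Bigr)-\frac BK\bigl(\Phi(j_1)-\Phi(j_0)\bigr).
\end{equation}

\medskip\noindent\emph{Summing over the tree.}
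Sum \eqref{eq:node} over the sources of all nodes of one level $g\ge1$. These sources are disjoint and cover a third of the stages, so the values $N$ add up to $BDk/3$. The second and third terms on the left add up to at most
\[
O(\log\log n)\E P+Dk=o(BDk\log n).
\]
Each node has $B$ sources, and the differences of $\Phi$ telescope over the nodes of the level. So the last terms on the right add up to at most
\[
\frac{B^2}{K}\cdot5Sw\le\frac{5}{c_0}\,Bkw\log n\le\frac{\gamma}{72}\,BDk\log n,
\]
where we use $w=O(D)$ and take $c_0$ large enough. Hence, for this level,
\[
w\sum_U\E|\cR_U|\ge\Bigl(\frac\gamma{18}-\frac\gamma{72}-o(1)\Bigr)BDk\log n .
\]
Dividing by $w$, summing over the $h$ levels and using \eqref{eq:charge} proves \eqref{eq:goal}.

For the second statement of the theorem, take $B=1$. Then $K=O(1)$, the stages have $\Theta(Dk)$ operations, and $h=\Omega(\log\log n)$.

For the first statement, take $B=\max\{1,\lceil\tau/t_u\rceil\}$. If $B>\sqrt{\log n}$, then $\log(2+\tau/t_u)\ge\frac12\log\log n$ and there is nothing to prove. Otherwise,
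\[
\E P\le Dk\bigl((2K+1)t_u+\tau\bigr)\le4DkKt_u .
\]
Comparing with \eqref{eq:goal} gives $t_u=\Omega(hB/K)=\Omega\bigl(\log\log n/(G\log(3B))\bigr)$. Finally, $\log(3B)=O(\log(2+\tau/t_u))$.
\end{proof}

\subsection{Applications to specific problems}

\begin{corollary}\label{cor:lower}
Both conclusions of Theorem~\ref{thm:generic} hold for every algorithm for
\begin{itemize}
\item $\ell_p$ heavy hitters with $\delta\le1/2$, taking $\tau=t_q/k$;
\item point query with $\delta\le n^{-\gamma}$, taking $\tau=t_q$;
\item $\ell_p$ estimation with $\delta\le n^{-\gamma}$, taking $k=1$ and $\tau=t_q$.
\end{itemize}
\end{corollary}

\begin{proof}
It suffices to implement $\Chk$. Consider the moment just before a call in stage $j$, and write $u=u_j$. Each block holds at most one target of stage $j$, together with items of lower stages. By \eqref{eq:noise}, a target that is still present has $|v_{i_{j,b}}|\ge0.9u$, and every other coordinate has magnitude at most $0.1u$. Each block has $\ell_1$ norm at most $1.1u$. For the first two problems this gives
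\[
\eps\|v\|_p\le1.1\,\eps k^{1/p}u\le0.275u .
\]

\paragraph{Heavy hitters.}
The call for $b=1$ makes a query before its update, and the other calls make no query. A call accepts if $t$ is in the returned list. We truncate the list if it is longer than allowed, so it has at most $(2/\eps)^p\le128k$ entries. With probability at least $1/2$ it contains all $k$ targets. At most $128k/\lambda=o(k)$ blocks contain more than $\lambda$ of its entries. So the expected number of exposed targets is at least $k/2-o(k)$.

\paragraph{Point query.}
The call queries $t$ before its update, and accepts if the answer has magnitude above $u/2$. A correct answer has magnitude at least $0.625u$ if $t=i_{j,b}$, and at most $0.375u$ for any other $t$ in the block. Replacing $i_{j,b}$ by $t$ gives a legal stream that does not depend on the random string. Hence each verdict is wrong with probability at most $\delta$. It follows that $i_{j,b}\in C_{j,b}$ with probability at least $1-\delta$, and that $\E|C_{j,b}|\le1+\delta n_0$. By Markov's inequality, $|C_{j,b}|>\lambda$ with probability at most $1/\lambda+n^{-\gamma/2}$. So each target is exposed with probability $1-o(1)$.

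\paragraph{$\ell_p$ estimation.}
The call makes its update, then queries, and accepts if the answer is below $u/3$. If $t=i_{j,1}$, then $\|v\|_p\le0.1u$ and a correct answer is at most $0.2u$. Otherwise the target is still present, so $\|v\|_p\ge0.9u$ and a correct answer is at least $0.45u$. We conclude as for point query.
\end{proof}

\section{A Matching Upper Bound}
\label{sec:upper}

The lower bound has one level for each halving of the range of scales. We now show that one probe per operation and level, up to a constant factor, is also enough.

\begin{theorem}\label{thm:upper}
Let $\eps$ and $c>0$ be constants, and let $1\le p\le2$. There is a cell probe algorithm for $\ell_p$ heavy hitters, point query and $\ell_2$ estimation with $S=O(\log n)$ and $\delta\le n^{-c}$ that has the following running times. Every query takes $O(1)$ probes, and any $m'$ consecutive updates take $O((m'+\log n)\log\log n)$ probes. These bounds hold with certainty, and the algorithm stores its own random bits.
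\end{theorem}

The algorithm keeps a linear sketch and buffers updates, as in \cite{AY20}. It uses two further observations. First, a query needs only the leading digits of the counters, so the lower digits can be updated lazily. Second, if recent updates make the vector much larger than it was, those updates alone determine the answer. So the position of the digits that we read never has to move up. The lazy updates follow the dyadic schedule familiar from online multiplication \cite{FS74}.

\begin{proof}
Let $\eta=\eps/20$. After each update we will compute estimates of $\|v\|_2$ and of all $v_i$, each with error at most $2\eta\|v\|_2$. We store a \emph{summary} of $O(1)$ words. It holds the square of the norm estimate and the $\lceil\eta^{-2}\rceil$ coordinate estimates of largest magnitude, with their indices.

Queries read only the summary. Some stored index has $|v_i|\le\eta\|v\|_2$, so every index that is not stored has $|v_i|\le5\eta\|v\|_2\le\eps\|v\|_p$. A point query may therefore return $0$ for it. For heavy hitters we return the $\lfloor(2/\eps)^p\rfloor$ indices with the largest estimates in magnitude. An index whose estimate is at least as large as that of a heavy hitter has magnitude above $(\eps/2)\|v\|_p$, and there are fewer than $(2/\eps)^p$ such indices. So the list is correct.

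\medskip\noindent\emph{The sketch.}
Call $\Pi\in\{-1,1\}^{m\times n}$ \emph{good} for $v$ if $y=\Pi v$ satisfies
\[
\bigl|\,\|y\|_2/\sqrt m-\|v\|_2\bigr|\le\eta\|v\|_2
\qquad\text{and}\qquad
\bigl|\langle\Pi e_i,y\rangle/m-v_i\bigr|\le\eta\|v\|_2\quad\text{for all }i .
\]
A uniform sign matrix, scaled by $1/\sqrt m$, preserves the squared length of a fixed vector to within a factor $1\pm\eta$ with probability $1-2^{-\Omega(\eta^2m)}$ \cite{Ach03}. Apply this to $v$ and to the vectors $v/\|v\|_2\pm e_i$. For a suitable $m=\Theta(\log n)$, the matrix is then good for a fixed $v$ with probability at least $1-n^{-c-2}$.

There are only $2^{O(n\log n)}$ possible vectors $v$. By a Chernoff bound and a union bound, as in \cite{New91}, there is a fixed list of $\poly(n)$ matrices such that, for every $v$, all but an $n^{-c-1}$ fraction of them are good. The algorithm draws $\Pi$ from this list and stores its number in $O(1)$ words.

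\medskip\noindent\emph{Phases and digits.}
We work in phases of $m$ updates, and keep a log of the updates in the current phase. We also store the exact sketch $y^0$ of the vector at the start of the phase. Let $\rho=m^2$. Choose $F=O(\log n/\log\log n)$ so that $\rho^F$ exceeds $M$ and all possible values of $\|v\|_2$ and $\|\Pi v\|_\infty$. For an integer $x$, let $[x]_d$ be the $d$th digit of $|x|$ in base $\rho$, taken with the sign of $x$. For $0\le d\le F+3$, define
\[
Y_d=[y^0]_d+\sum_{(i,\Delta)\text{ in the log}}[\Delta]_d\,\Pi e_i .
\]
Then $\Pi v=\sum_d\rho^dY_d$ and $\|Y_d\|_\infty\le(m+1)\rho$. So one vector $Y_d$ fits in $O(\log m)$ words, and all of them fit in $O(m)$ words. For any $f$, the vector $\hat y=\sum_{d\ge f}\rho^dY_d$ satisfies
\begin{equation}\label{eq:trunc}
\|\Pi v-\hat y\|_\infty\le4m\rho^f .
\end{equation}

We store a copy of each $Y_d$, which need not be up to date, and a pointer $f$. We also store the sum $q\in\Z^n$ of the updates since $f$ was last set. A phase starts with $f=F$, $q=0$ and $Y_d=[y^0]_d$. We maintain two invariants:
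\begin{itemize}
\item the copies of $Y_f,\ldots,Y_{f+3}$ are up to date;
\item $\|v-q\|_2\le\rho^{f+2}$, provided $\Pi$ has been good for every value of $v$ in this phase.
\end{itemize}
The vector $q$ has at most $m$ nonzero entries. We keep them in two balanced search trees, ordered by index and by magnitude, together with $\|q\|_2^2$. Changing an entry or finding the $O(1)$ largest entries takes $O(\log m)$ probes. To reset $q$ we discard the trees; only $O(m)$ nodes are created in a phase.

\medskip\noindent\emph{An update.}
We append the update to the log and apply it to $q$ and to $Y_f,\ldots,Y_{f+3}$. Then we run the following steps, which we analyze assuming that $\Pi$ has been good throughout the phase.
\begin{enumerate}
\item If $\|q\|_2\ge\rho^{f+3}$, use $\|q\|_2$ and the entries of $q$ as estimates, and stop. This is accurate because $\|v-q\|_2\le\|q\|_2/\rho$.

\item Otherwise $\|v\|_2\le2\rho^{f+3}$, so $\|\Pi v\|_\infty\le4\sqrt m\,\rho^{f+3}$. By \eqref{eq:trunc}, $\|\hat y\|_\infty<\rho^{f+4}/2$. Thus $\hat y$ is determined by its residue modulo $\rho^{f+4}$, and we compute it from $Y_f,\ldots,Y_{f+3}$.

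If $f=0$ or $\|\hat y\|_2\ge\sqrt m\,\rho^{f+1}/2$, use $\|\hat y\|_2/\sqrt m$ and $\langle\Pi e_i,\hat y\rangle/m$ as estimates, and stop. For $f=0$ we have $\hat y=\Pi v$. In the other case \eqref{eq:trunc} gives $\|\Pi v-\hat y\|_2\le(8/m)\|\hat y\|_2$. So the errors are at most $(\eta+O(1/m))\|v\|_2\le2\eta\|v\|_2$.

\item Otherwise $\|\Pi v\|_2/\sqrt m\le\rho^{f+1}/2+4m\rho^f\le0.6\rho^{f+1}$, so $\|v\|_2\le\rho^{f+1}$. Decrease $f$ by one and set $q=0$, which preserves the second invariant. Bring the new $Y_f$ up to date as described next, and return to step 2.
\end{enumerate}

\medskip\noindent\emph{Lowering the pointer.}
Number the decrements of a phase $1,2,\ldots$, and regard the start of the phase as decrement $0$. For each decrement we record the current length of the log. Consider decrement $a$, which sets $f=F-a$, and let $2^g$ be the largest power of two dividing $a$. We read the updates logged between decrements $a-2^g$ and $a$. We add their contributions to the copies of $Y_{F-a'}$, for all $a'$ with $a\le a'<a+2^g$ and $a'\le F$.

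The decrements that touch $Y_{F-a}$ are $a$ itself and the positive numbers obtained from $a$ by repeatedly clearing the lowest set bit. The parts of the log that they read partition the log up to decrement $a$. So after decrement $a$, the copy of $Y_{F-a}$ has received every update of the phase exactly once. This restores the first invariant.

For a fixed $g$, different decrements read disjoint parts of the log and touch disjoint sets of vectors $Y_d$. Together they cost $O(m+F\log m)=O(m)$ probes. There are $O(\log m)$ values of $g$, so lowering the pointer costs $O(m\log m)$ probes per phase.

The remaining work is $O(\log m)$ probes per update and per decrement. At the end of a phase, $O(m)$ probes suffice to compute the new $y^0$ from the log and to reset the copies. Hence a phase costs $O(m\log m)$ probes, whether or not $\Pi$ is good. Any $m'$ consecutive updates meet at most $m'/m+2$ phases, which gives the time bound. The space is $O(m)$ words. A summary can be wrong only if $\Pi$ is not good for one of the at most $m+1$ values of $v$ in its phase. This has probability at most $(m+1)n^{-c-1}\le n^{-c}$.
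\end{proof}

Define the \emph{window time} of an algorithm as the maximum, over all streams and all windows of $\lceil\log n\rceil$ consecutive operations, of the expected number of probes per operation in the window.

\begin{corollary}\label{cor:tight}
Let $\eps$ be constant. Consider $\ell_p$ heavy hitters with $n^{-O(1)}\le\delta\le1/2$, or point query or $\ell_2$ estimation with $\delta=n^{-\Theta(1)}$. For every sufficiently large constant $C$, the optimal window time of a cell probe algorithm with $C\log n$ words is $\Theta(\log\log n)$.
\end{corollary}
\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. For the lower bound, $k$ and $G$ are constant. By Corollary~\ref{cor:lower}, some stream has $O(\log n)$ consecutive operations that take $\Omega(\log n\log\log n)$ probes in expectation. These operations are covered by $O(1)$ windows.
\end{proof}

\end{document}
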